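\documentclass{amsproc}

\usepackage{amssymb,enumerate,epigraph}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]
 {\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}{\end{genericthm*}}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Gb}{\mathbf G}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Fc}{\mathcal F}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\varkappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\ov}{\overline}
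\newcommand{\un}{\underline}
\newcommand{\wh}{\widehat}
\newcommand{\so}{\operatorname{\mathsf s}}
\newcommand{\ta}{\operatorname{\mathsf t}}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Realization of Poisson boundaries]{Amenability of groupoids and \\ realization of Poisson boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of B\"uhler\,--\,Kaimanovich and Chu\,--\,Li, every amenable measured groupoid carries an equivariant Markov chain with trivial Poisson boundary. We determine all the boundaries that can occur. A space acted upon by an arbitrary measured groupoid is the Poisson boundary of a non-degenerate equivariant chain if and only if it is amenable and strongly approximately transitive. In particular, the necessary conditions of Zimmer and Jaworski characterize the Poisson boundaries of ordinary non-degenerate random walks on second countable locally compact groups. We also describe the boundaries of symmetric chains and the possible pairs of forward and backward boundaries, and deduce a discretization theorem for lattices. These results concern measure classes, and we show that the analogous statement for individual stationary measures is false.
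\end{abstract}

\maketitle

\epigraph{``Would you tell me, please, which way I ought to go from here?'' \newline ``That depends a good deal on where you want to get to,'' said the Cat.}{\textit{Alice's Adventures in Wonderland}\\ \textsc{Lewis Carroll}}

\section*{Introduction}

$\mathbf{1^o.}$ Ever since Furstenberg attached a boundary to a random walk on a group \cite{Fur63}, the theory has been mostly occupied with the \emph{direct problem}: the walk is given, and its boundary has to be found. The \emph{inverse problem}, in which one is given a measure class preserving action and looks for a walk, is almost as old. It has two classical instances.

The first one is the action on a single point. Furstenberg conjectured \cite{Fur73}, and Kaimanovich\,--\,Vershik \cite{KV83} and Rosenblatt \cite{Ros81} proved, that a point is a Poisson boundary of a locally compact group precisely when the group is amenable. The second one is the action of a lattice on the boundary of the ambient semisimple group, which is realized by the \emph{discretization} procedure of Furstenberg \cite{Fur71} and Lyons\,--\,Sullivan \cite{LS84}. This line was continued by Connell\,--\,Muchnik \cite{CM07} for hyperbolic spaces and, recently, by Derimay \cite{Der26} for lattices in locally compact groups; see also \cite{ALSW26,ER26}.

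\medskip

$\mathbf{2^o.}$ Kaimanovich \cite{Kai05} put these matters into the framework of equivariant Markov chains on \emph{measured groupoids}. He showed that a groupoid carrying a Liouville chain is amenable. More generally, he extended a theorem of Zimmer \cite{Zim78} by showing that a groupoid always acts amenably on the Poisson boundary. The converse of the first statement is the main theorem of B\"uhler\,--\,Kaimanovich \cite{BK20}, obtained independently by Chu\,--\,Li \cite{CL18}. It solves the inverse problem for the trivial space. Our purpose is to \emph{solve it for all spaces}.

\medskip

$\mathbf{3^o.}$ General solutions are known if one is prepared to relax the notion of a random walk. Any amenable action of a group $G$ is the boundary of an equivariant chain on the product of $G$ by a \emph{countable set}, by Elliott\,--\,Giordano \cite{EG93} and Adams\,--\,Elliott\,--\,Giordano \cite{AEG94}. For walks on $G$ itself whose step distribution \emph{depends on time}, the boundaries are amenable and approximately transitive by Connes\,--\,Woods \cite{CW89}, and the converse is due to Elliott\,--\,Giordano \cite{EG99}.

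Ordinary random walks are subject to a more severe restriction, isolated by Jaworski \cite{Jaw94,Jaw95}. Their boundaries are \emph{strongly approximately transitive} (SAT): the harmonic measure $\nu$ satisfies
$$
\sup_{g\in G} g\nu(A)=1 \qquad\text{for every non-negligible set } A\;.
$$
We use this term when the property holds for a probability measure \emph{equivalent} to the given quasi-invariant one, as is the case for non-degenerate walks. For groupoids it is imposed fibrewise. The definitions are collected in Section~\ref{sec:1}.

\medskip

$\mathbf{4^o.}$ In Section~\ref{sec:2} we prove that there are no further obstructions.

\begin{namedthm*}{Theorem \ref{thm:A}}
A space acted upon by a measured groupoid is the Poisson boundary of a non-degenerate equivariant Markov chain if and only if it is amenable and SAT.
\end{namedthm*}

The trivial space is always SAT, and for it this is the theorem of \cite{BK20,CL18}. The realization of amenable actions by chains on $G\times\NN$ is another particular case (Remark~\ref{rem:EG}). As far as we know, Theorem~\ref{thm:A} is new already for countable groups.

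The boundary of the time reversed chain can be prescribed as well. Two $G$-spaces $(Y,\eta)$ and $(Y',\eta')$ are \emph{jointly SAT} if for any non-negligible $A\subset Y$ and $B\subset Y'$ the numbers $g\eta(A)$ and $g^{-1}\eta'(B)$ can be made close to~1 simultaneously. This notion also has a groupoid version.

\begin{namedthm*}{Theorem \ref{thm:B}}
Two spaces are the forward and the backward Poisson boundaries of a non-degenerate equivariant chain preserving a given quasi-invariant probability measure on the objects if and only if they are amenable and jointly SAT. If the two spaces coincide, then the chain can be chosen symmetric.
\end{namedthm*}

\medskip

$\mathbf{5^o.}$ As in \cite{KV83,BK20}, our step distribution is an infinite convex combination $\mu=\sum t_i\mu_i$ in which each term is adjusted to the preceding ones. The new difficulty is that the harmonic measure is unknown too. It has to solve the equation $\mu\nu=\nu$ exactly and to lie in the prescribed class, whereas the hypotheses only provide approximations. We fix a reference measure $\eta$ and solve the truncated equations
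$$
\nu_i=\sum_{j<i}t_j\mu_j\nu_i+\Bigl(\sum_{j\ge i}t_j\Bigr)\eta \;.
$$
The SAT property allows us to choose the next term in such a way that $\mu_i\nu_i$ is close to $\eta$. Then the first order term in $\nu_{i+1}-\nu_i$ cancels, and this difference is \emph{quadratic} in $q_i=t_i/\sum_{j\ge i}t_j$. The measures $\nu_i$ therefore converge in total variation as soon as $\sum q_i^2<\infty$. This is the ``simple records'' condition, which was used for constructing non-Liouville walks by Frisch\,--\,Hartman\,--\,Tamuz\,--\,Vahidi Ferdowsi \cite{FHTV19} and Erschler\,--\,Kaimanovich \cite{EK19}. Amenability enters in the spirit of the time dependent theory mentioned in $\mathbf{3^o}$, and ensures that there are no extra harmonic functions.

\medskip

$\mathbf{6^o.}$ Section~\ref{sec:3} deals with groups. Every amenable quotient of a Poisson boundary turns out to be a Poisson boundary in its own right. On an amenable group every Poisson boundary can be obtained from a measure whose reflection is Liouville. We also obtain

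\begin{namedthm*}{Theorem \ref{thm:lattice}}
The Poisson boundary of any non-degenerate random walk on a second countable locally compact group is the Poisson boundary of a random walk on any of its lattices. The latter walk can be chosen symmetric if the former one is.
\end{namedthm*}

Derimay \cite{Der26} proves this under a Harnack type condition on the step distribution, and with a control of moments. We need no such condition, but we keep track of the measure class only.

Finally, we examine whether Theorem~\ref{thm:A} can be strengthened. One cannot ask for finite entropy even when the space is a point, by Erschler \cite{Ers04}. One might hope to prescribe the harmonic measure itself, provided it is stationary for some non-degenerate walk. One might also hope that, for degenerate walks, it is enough to have the SAT property for a merely absolutely continuous measure, which is Jaworski's original definition. Both statements are false (Theorem~\ref{thm:exact} and Proposition~\ref{prp:deg}).

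\section{Amenable and strongly approximately transitive spaces} \label{sec:1}

\subsection{Measured groupoids and their spaces}

We follow the conventions of \cite{BK20}; see \cite{ADR00} for more details. All Borel spaces are standard, and all measures are $\si$-finite. Let $\Gb$ be a Borel groupoid with the set of objects $X$. The \textsf{source} and the \textsf{target} of $g\in\Gb$ are denoted by $\so g=\un g$ and $\ta g=\ov g$, so that $gh$ is defined when $\un g=\ov h$. For $x\in X$ and $V,W\subset X$ put
$$
\Gb^x=\{g:\ov g=x\}\;,\qquad \Gb^V_W=\{g:\ov g\in V,\ \un g\in W\}\;.
$$
We fix a \textsf{Haar system}, i.e., a proper Borel family of non-zero measures $\la^x$ on $\Gb^x$ with $g\la^{\un g}=\la^{\ov g}$. We also fix a probability measure $\ka$ on $X$ such that the inversion preserves the class of the measure $\la\star\ka=\int\la^x\,d\ka(x)$. In particular, the preimages of negligible sets under both $\so$ and $\ta$ are negligible.

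Let $\Gb$ act in a Borel way on a space $Y$ with a projection $p:Y\to X$, so that $g$ maps the fibre $Y^{\un g}$ onto $Y^{\ov g}$. A \textsf{system} on $Y$ is a Borel family $\xi=\{\xi^x\}$ of finite signed measures on the fibres, considered up to a negligible set of $x$. We write
$$
g\xi=g\xi^{\un g}\;,\qquad \|\xi\|=\int\|\xi^x\|\,d\ka(x)\;,\qquad \|\xi\|_\infty=\esssup_x\|\xi^x\|\;,
$$
where the norm of a measure is its total variation.

\begin{dfn}
We call $Y$ a \textsf{$\Gb$-space} if it is endowed with the class of a system of probability measures $\eta$ such that $g\eta\sim\eta^{\ov g}$ for a.e.\ $g\in\Gb$. Any probability system fibrewise equivalent to $\eta$ is called a \textsf{reference system}.
\end{dfn}

The basic examples are the \textsf{trivial space} $Y=X$ and the groupoid $\Gb$ itself with the Haar class. Reference systems on $\Gb$ are called \textsf{non-degenerate}.

We denote by $L^1(Y)$ the space of systems with $\xi^x\prec\eta^x$ and $\|\xi\|<\infty$, and identify them with the measures $\int\xi^x d\ka(x)$ on $Y$. Its dual is $L^\infty(Y)$. The closed convex subset of $L^1(Y)$ which consists of probability systems is denoted by $\Pc(Y)$. Taking for densities the rational simple functions over a countable generating algebra, one obtains a sequence in $L^1(Y)$ which is \textsf{fibrewise dense}, i.e., dense in $L^1(Y^x,\eta^x)$ for a.e.\ $x$. Normalizing the strictly positive ones gives a fibrewise dense sequence of reference systems in $\Pc(Y)$.

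\subsection{Convolution} \label{sec:conv}

The \textsf{convolution} of a system $\al$ on $\Gb$ and a system $\xi$ on $Y$ is
$$
(\al\xi)^x=\int g\xi\,d\al^x(g)\;.
$$
It is associative, and its unit is $\iota=\{\de_x\}$. Let $\Lc$ be the set of \textsf{lazy systems}
$$
\mu^x=a(x)\de_x+(1-a(x))\theta^x\;,\qquad \theta\in\Pc(\Gb),\quad 0\le a\le1\;.
$$
It is closed under convolution and countable convex combinations. We have the inclusions $\Lc\,\Pc(Y)\subset\Pc(Y)$, $L^1(\Gb)\Pc(Y)\subset L^1(Y)$, and $L^1(\Gb)\Lc\subset L^1(\Gb)$.

If $\al$ belongs to the linear span of $L^1(\Gb)\cup\Lc$, and $\xi,\xi'$ are probability systems, then
\begin{equation} \label{eq:conv}
\|(\al\xi)^x\|\le\|\al^x\|\;,\qquad
\|(\al\xi-\al\xi')^x\|\le\int\|(\xi-\xi')^{\un g}\|\,d|\al^x|(g)\;.
\end{equation}
Since $\so|\al|\prec\ka$, the map $\xi\mapsto\al\xi$ is \emph{continuous} on probability systems with respect to $\|\cdot\|$. For $\al\in\Lc$ it is a \emph{contraction} with respect to $\|\cdot\|_\infty$, although not necessarily with respect to $\|\cdot\|$.

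The image of a measure $\mu$ on $\Gb$ under the inversion is denoted by $\check\mu$. A system $\mu\in\Pc(\Gb)$ is \textsf{balanced} if $\so\mu=\ka$, i.e., if $\check\mu\in\Pc(\Gb)$, and \textsf{symmetric} if $\check\mu=\mu$. There always exists a non-degenerate symmetric system $\theta_0$. Indeed, take a non-degenerate $\theta$ and disintegrate $\check\theta=\int\tau^x\,d(\so\theta)(x)$ over the target map. Then $\tau$ is non-degenerate, and $\theta_0=\theta\tau$ is the law of $u^{-1}v$, where $x$ is sampled from $\so\theta$, and $u,v$ are then independently sampled from $\tau^x$.

\subsection{Amenability}

A $\Gb$-space is amenable if its action groupoid $\Gb\ltimes Y$ is amenable. The asymptotic invariance condition used in \cite{BK20} takes the following form.

\begin{dfn} \label{dfn:am}
A $\Gb$-space $(Y,\eta)$ is \textsf{amenable} if there is a sequence of Borel families $\vt_n=\{\vt_n^y\}_{y\in Y}$ of probability measures $\vt_n^y\prec\la^{p(y)}$ such that
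$$
\iint\|g\vt_n^y-\vt_n^{gy}\|\,d\eta^{\un g}(y)\,dm(g)\to0
$$
for every finite positive measure $m\prec\la\star\ka$.
\end{dfn}

Thus, the trivial space is amenable if and only if $\Gb$ is.

\subsection{Strong approximate transitivity}

\begin{dfn}
A system $\xi\in\Pc(Y)$ is \textsf{contractible} if for a.e.\ $x\in X$
$$
\esssup_{g\in\Gb^x}g\xi(A)=1\qquad\text{for all Borel } A\subset Y^x \text{ with } \eta^x(A)>0\;.
$$
The space $Y$ is \textsf{strongly approximately transitive (SAT)} if it has a contractible reference system.
\end{dfn}

For a bounded Borel function $F$ on $Y$ let $\wh F(x)$ be its essential supremum on $(Y^x,\eta^x)$. In the group case the following lemma is due to Jaworski \cite{Jaw94,Jaw95}.

\begin{lem} \label{lem:sat}
The following conditions on $\xi\in\Pc(Y)$ are equivalent:
\begin{enumerate}[{\rm (i)}]
\item $\xi$ is contractible;
\item for any bounded Borel $F$ and $\ep>0$ the set $\{g:\langle F,g\xi\rangle>\wh F(\ov g)-\ep\}$ has positive measure $\la^x$ for a.e.\ $x$;
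\item the set $\Pc(\Gb)\xi$ is dense in $\Pc(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i)$\implies$(ii) Apply the definition to $A=\{y\in Y^x:F(y)>\wh F(x)-\ep/2\}$.

(ii)$\implies$(iii) There is $\be\in\Pc(\Gb)$ concentrated on the set from (ii), and
$$
\langle F,\be\xi\rangle\ge\int\wh F\,d\ka-\ep\ge\langle F,\zeta\rangle-\ep\qquad\forall\,\zeta\in\Pc(Y)\;.
$$
Hence no functional separates $\zeta$ from the convex set $\Pc(\Gb)\xi$.

(iii)$\implies$(i) Each term of a fibrewise dense sequence in $\Pc(Y)$ is, in a.e.\ fibre, the limit of a sequence from $\Pc(\Gb)\xi$. Therefore, for a.e.\ $x$ every conditional measure $\eta^x(\,\cdot\,|A)$ is a norm limit of absolutely continuous averages of the measures $g\xi$, $g\in\Gb^x$.
\end{proof}

\begin{dfn}
Two $\Gb$-spaces $(Y,\eta)$ and $(Y',\eta')$ are \textsf{jointly SAT} if for any Borel sets $A\subset Y$ and $B\subset Y'$ the essential supremum over $\Gb$ of the function
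\begin{equation} \label{eq:joint}
g\mapsto\min\bigl\{g\eta(A),\,g^{-1}\eta'(B)\bigr\}
\end{equation}
is either 0 or 1.
\end{dfn}

This condition is symmetric in $Y$ and $Y'$. Let us call a Borel set $H\subset\Gb$ \textsf{thick} if $H\cap\Gb^V_W$ is non-negligible whenever $\Gb^V_W$ is.

\begin{lem} \label{lem:thick}
Let $Y,Y'$ be jointly SAT. Then for any $\xi\in\Pc(Y)$, $\xi'\in\Pc(Y')$, any bounded Borel functions $F$ on $Y$ and $F'$ on $Y'$, and any $\ep>0$ the set
$$
H=\Bigl\{g:\ \langle F,g\xi\rangle>\wh F(\ov g)-\ep,\quad \langle F',g^{-1}\xi'\rangle>\wh{F'}(\un g)-\ep\Bigr\}
$$
is thick. In particular, all systems from $\Pc(Y)$ and $\Pc(Y')$ are contractible.
\end{lem}

\begin{proof}
We may assume that $|F|,|F'|\le1$ and $\ep<1$. Put $\de=\ep/5$, and let $\Gb^V_W$ be non-negligible. The sets
$$
X_C=\bigl\{x:\|(\xi^x-C\eta^x)^+\|<\de,\ \|(\xi'^x-C\eta'^x)^+\|<\de\bigr\}
$$
increase to a set of full measure as $C\to\infty$, so that we may assume that $V,W\subset X_C$ for some $C\ge 1$. Put
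$$
A=\{y:p(y)\in V,\ F(y)>\wh F(p(y))-\de\}\;,
$$
and define $B\subset Y'$ in the same way by using $W$ and $F'$. The function \eqref{eq:joint} is a.e.\ positive on $\Gb^V_W$ and vanishes elsewhere. Hence it exceeds $1-\de/C$ on a non-negligible subset of $\Gb_W^V$. On this subset $g\xi(Y\setminus A)<2\de$, whence $\langle F,g\xi\rangle>\wh F(\ov g)-5\de$. The second inequality is obtained in the same way.

Taking $W=X$ and $V=\{x:\la^x(H)=0\}$, we see that $V$ is negligible, which gives condition (ii) of Lemma~\ref{lem:sat}.
\end{proof}

Applied to indicator functions, the lemma also shows that the joint SAT property does not depend on the choice of the reference systems.

\section{Markov chains on groupoids with a prescribed boundary} \label{sec:2}

\subsection{Poisson boundaries} \label{sec:PB}

A system $\mu\in\Lc$ determines the \textsf{equivariant Markov chain} on $\Gb$ with the transition probabilities $\pi^g=g\mu$. Its sample paths stay in the fibres $\Gb^x$. A function $f\in L^\infty(\Gb^x,\la^x)$ is \textsf{harmonic} if $f(g)=\langle f,g\mu\rangle$ almost everywhere. If $\nu\in\Pc(Y)$ is \textsf{stationary}, i.e., $\mu\nu=\nu$, then for a.e.\ $x$ the \textsf{Poisson transform}
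$$
\Pi^xF(g)=\langle F,g\nu\rangle\;,\qquad F\in L^\infty(Y^x,\eta^x),\quad g\in\Gb^x\;,
$$
takes values in the space of bounded harmonic functions.

\begin{dfn}
The pair $(Y,\nu)$ is the \textsf{Poisson boundary} of $\mu$ if $\nu$ is stationary and for a.e.\ $x$ the map $\Pi^x$ is an isometry onto the space of bounded harmonic functions on $\Gb^x$. We then call $\nu$ the \textsf{harmonic system}, and also say that the $\Gb$-space $Y$ is the Poisson boundary of $\mu$.
\end{dfn}

This is the usual notion. Indeed, taking limits along sample paths identifies the bounded harmonic functions with the $L^\infty$ space of the exit $\si$-algebra, and a surjective unital isometry of $L^\infty$ spaces comes from an isomorphism of the underlying spaces. In particular, the limit of $g_n\nu(A)$ along a sample path $(g_n)$ is almost surely 0 or 1. The chain is \textsf{fibrewise Liouville} if its boundary is the trivial space.

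The maps $\Pi^x$ are almost all isometric if and only if $\nu$ is contractible. If, in addition, $\mu$ is non-degenerate, then $\nu^x(A)=\int g\nu(A)\,d\mu^x(g)>0$ whenever $\eta^x(A)>0$, so that $\nu$ is a reference system.

\begin{thm} \label{thm:A}
The following conditions on a $\Gb$-space $Y$ are equivalent:
\begin{enumerate}[{\rm (i)}]
\item $Y$ is the Poisson boundary of a non-degenerate system $\mu\in\Pc(\Gb)$;
\item $Y$ is amenable and SAT.
\end{enumerate}
Under these conditions the harmonic system can be chosen arbitrarily close in norm to any given contractible reference system.
\end{thm}

If $\mu$ is balanced, then $\ka$ is a stationary measure of the induced chain on $X$, and $\check\mu$ determines the time reversed chain.

\begin{thm} \label{thm:B}
The following conditions on $\Gb$-spaces $Y,Y'$ are equivalent:
\begin{enumerate}[{\rm (i)}]
\item there is a non-degenerate balanced system $\mu$ such that $Y$ and $Y'$ are the Poisson boundaries of $\mu$ and $\check\mu$, respectively;
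\item $Y$ and $Y'$ are amenable and jointly SAT.
\end{enumerate}
If these conditions hold and $Y=Y'$, then $\mu$ can be chosen symmetric.
\end{thm}

For $Y=Y'=X$ the function \eqref{eq:joint} takes the values 0 and 1 only, whence

\begin{cor}
A measured groupoid is amenable if and only if it carries a non-degenerate fibrewise Liouville chain which is symmetric with respect to the given measure $\ka$.
\end{cor}

By the 0--2 laws, passing from this system $\mu$ to $\frac12(\mu+\mu^2)$ makes the fibrewise tail boundaries trivial and the convolution powers asymptotically invariant, see \cite[Sections 2.5 and 2.6]{BK20}.

\subsection{Blocks}

Let us fix a reference system $\eta$ on a $\Gb$-space $Y$. The role of the mean discrepancy from \cite{BK20} will be played by the \textsf{excess}
$$
D(\al,\mu)=\int\bigl(\|(\al\mu)^x\|-\|(\al\eta)^x\|\bigr)^+d\ka(x)\;,\qquad\al\in L^1(\Gb),\ \mu\in\Lc\;.
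$$
It is small when all the cancellation that $\al$ undergoes on $Y$ already takes place after one step of $\mu$.

\begin{dfn}
Given $\xi\in\Pc(Y)$, a finite set $\Fc\subset L^1(\Gb)$, and $\ep>0$, a system $\mu\in\Lc$ is a \textsf{$(\xi,\Fc,\ep)$-block} if
$$
\|\mu\xi-\eta\|<\ep\qquad\text{and}\qquad D(\al,\mu)<\ep\quad\forall\,\al\in\Fc\;.
$$
\end{dfn}

The set of $(\xi,\Fc,\ep)$-blocks is convex, and by \eqref{eq:conv} it is open in $(\Lc,\|\cdot\|)$. Amenability enters our constructions through the next lemma only.

\begin{lem} \label{lem:fact}
Let $Y$ be amenable. For any finite $\Fc\subset L^1(\Gb)$ and $\ep>0$ there are finitely many positive systems $\ga_a\in L^1(\Gb)$ with $\sum_a\ga_a\in\Pc(\Gb)$, and systems $\eta_a\in\Pc(Y)$, such that
\begin{enumerate}[{\rm (i)}]
\item $\|\sum_a\ga_a\eta_a-\eta\|<\ep$;
\item $D(\al,\sum_a\ga_a\si_a)<\ep$ for all $\al\in\Fc$ and for any choice of $\si_a\in\Pc(\Gb)$.
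\end{enumerate}
\end{lem}

\begin{proof}
Take a family $\vt=\vt_n$ from Definition~\ref{dfn:am} such that the functions
$$
e_\al(x)=\iint\|h\vt^y-\vt^{hy}\|\,d\eta^{\un h}(y)\,d|\al^x|(h)\;,\qquad\al\in\Fc\;,
$$
have $\ka$-integrals less than $\ep$. Given a finite Borel partition $Y=\bigsqcup_a Y_a$, let $\vt_a^y$ be the restriction of $\vt^y$ to the set $\{g:g^{-1}y\in Y_a\}$, and put
$$
\ga_a^x=\int\vt_a^y\,d\eta^x(y)\;,\qquad\eta_a^x=\eta^x(\,\cdot\,|Y_a)
$$
(with $\eta^x_a=\eta^x$ if $\eta^x(Y_a)=0$). The sum $\ga=\sum_a\ga_a\in\Pc(\Gb)$ does not depend on the partition.

We first check that (ii) holds for every partition. The measures $h\vt_a^y$ and $\vt_a^{hy}$ are the restrictions of $h\vt^y$ and $\vt^{hy}$ to the same set $\{g:g^{-1}hy\in Y_a\}$, so that
$$
\sum_a\|h\vt_a^y-\vt_a^{hy}\|=\|h\vt^y-\vt^{hy}\|\;.
$$
Replacing $h\vt^y_a$ with $\vt_a^{hy}$ in
$$
(\al\ga_a)^x=\iint h\vt_a^y\,d\eta^{\un h}(y)\,d\al^x(h)
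$$
produces the measure $\int\vt_a^y\,d(\al\eta)^x(y)$. The norms of the latter measures sum up to at most $\|(\al\eta)^x\|$. Therefore,
$$
\Bigl\|\Bigl(\al\sum_a\ga_a\si_a\Bigr)^x\Bigr\|\le\sum_a\|(\al\ga_a)^x\|\le\|(\al\eta)^x\|+e_\al(x)\;,
$$
which gives (ii).

For (i), sample $x$ from $\ka$, then $y$ from $\eta^x$, and then $g$ from $\vt^y$. The law of $g$ is $\ga$. Since $\vt^y\prec\la^x$, the conditional law of $y$ given $g$ is absolutely continuous with respect to $\eta^{\ov g}$. Hence the conditional law $\zeta_g$ of $g^{-1}y$ is absolutely continuous with respect to $\eta^{\un g}$. We have $d\ga_a(g)=\zeta_g(Y_a)\,d\ga(g)$, and
$$
\eta^x=\int g\zeta_g\,d\ga^x(g)\;,\qquad
\sum_a(\ga_a\eta_a)^x=\int g\Bigl(\sum_a\zeta_g(Y_a)\,\eta_a^{\un g}\Bigr)d\ga^x(g)\;.
$$
Along a refining sequence of partitions generating the Borel $\si$-algebra the measure in parentheses converges to $\zeta_g$ in norm, by the martingale convergence theorem. By dominated convergence, (i) holds for a sufficiently fine partition.
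\end{proof}

\begin{prp} \label{prp:block}
If $Y$ is amenable and $\xi\in\Pc(Y)$ is contractible, then for any $\Fc$ and $\ep$ there is a non-degenerate $(\xi,\Fc,\ep)$-block in $\Pc(\Gb)$.
\end{prp}

\begin{proof}
Take $\ga_a,\eta_a$ from Lemma~\ref{lem:fact}. By Lemma~\ref{lem:sat} there are $\si_a\in\Pc(\Gb)$ with $\si_a\xi$ arbitrarily close to $\eta_a$, and then $\sum_a\ga_a\si_a$ is a block by the continuity of convolution. It remains a block after being mixed with a small multiple of $\theta_0$.
\end{proof}

\subsection{Convex combinations of blocks} \label{sec:comb}

Fix a fibrewise dense sequence $(\al_l)$ in $L^1(\Gb)$. Given numbers $q_i\in(0,1)$ and systems $\mu_i\in\Lc$, $i\ge1$, put $\mu_0=\iota$ and
$$
r_i=\prod_{1\le j<i}(1-q_j)\;,\qquad t_i=q_ir_i\;,\qquad S_i=\sum_{1\le j<i}t_j\mu_j\;.
$$
All measures $S_i^x$ have mass $1-r_i$, so that we can define
$$
U_i=r_i\sum_{k\ge0}S_i^k\in\Lc\;,\qquad\nu_i=U_i\eta\in\Pc(Y)\;,
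$$
where $S_i^k$ are the convolution powers. Then $\nu_1=\eta$, and
\begin{equation} \label{eq:trunc}
U_i=U_iS_i+r_i\iota\;,\qquad\nu_i=S_i\nu_i+r_i\eta\;.
\end{equation}
Let $\Fc_i=\{\al_lU_k:k,l\le i\}$. By continuity, we can choose $\ep_i\in(0,q_i]$ such that for $\xi\in\Pc(Y)$
\begin{equation} \label{eq:epsi}
\|\xi-\eta\|<\ep_i\implies\|\mu_jU_i\xi-\mu_jU_i\eta\|\le q_i\qquad\forall\,0\le j<i\;.
\end{equation}
We say that the sequence $(q_i,\mu_i)$ is \textsf{consistent} if each $\mu_i$ is a $(\nu_i,\Fc_i,\ep_i)$-block. The data $\nu_i,\Fc_i,\ep_i$ depend on $q_1,\dots,q_i$ and $\mu_1,\dots,\mu_{i-1}$ only, so that consistent sequences can be built inductively. Our main technical result is

\begin{thm} \label{thm:tech}
Let the reference system $\eta$ be contractible, and let $(q_i,\mu_i)$ be a consistent sequence with $\sum q_i=\infty$ and $\sum q_i^2<\infty$. Then the systems $\nu_i$ converge to a system $\nu\in\Pc(Y)$ with
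\begin{equation} \label{eq:rate}
\|\nu-\nu_i\|\le3\sum_{j\ge i}q_j^2\;,
\end{equation}
and $(Y,\nu)$ is the Poisson boundary of $\mu=\sum_{i\ge1}t_i\mu_i$.
\end{thm}

\begin{proof}
Since $\sum q_i=\infty$, we have $r_i\to0$ and $\sum_{j\ge i}t_j=r_i$. In particular, $\mu\in\Lc$.

\smallskip

\emph{Convergence.} Expand $U_{i+1}$ into words in $\mu_1,\dots,\mu_i$, and cut each word at the first occurrence of $\mu_i$, if there is one. This gives
$$
U_{i+1}=(1-q_i)U_i+q_iU_i\mu_iU_{i+1}\;,
$$
whence
\begin{equation} \label{eq:diff}
\nu_{i+1}-\nu_i=q_i\,(U_i\mu_i\nu_{i+1}-U_i\eta)\;.
\end{equation}
In particular, $\|\nu_{i+1}-\nu_i\|_\infty\le2q_i$. We now substitute this bound back into \eqref{eq:diff}. Lazy systems contract the norm $\|\cdot\|_\infty$, and \eqref{eq:epsi} applies to $\xi=\mu_i\nu_i$. Therefore, for $0\le j<i$
\begin{equation} \label{eq:quad}
\begin{aligned}
\|\mu_j\nu_{i+1}-\mu_j\nu_i\|
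&\le q_i\|\mu_jU_i\mu_i(\nu_{i+1}-\nu_i)\|_\infty+q_i\|\mu_jU_i\mu_i\nu_i-\mu_jU_i\eta\| \\
&\le3q_i^2\;.
\end{aligned}
\end{equation}
The case $j=0$ gives the convergence and \eqref{eq:rate}. By \eqref{eq:trunc} we have $\|\mu\nu_i-\nu_i\|\le2r_i$, so that $\mu\nu=\nu$.

\smallskip

\emph{The Poisson transform is isometric.} By \eqref{eq:quad},
$$
\|\mu_j\nu-\eta\|\le\|\mu_j\nu_j-\eta\|+\|\nu_{j+1}-\nu_j\|_\infty+3\sum_{i>j}q_i^2
\le3q_j+3\sum_{i>j}q_i^2\to0\;.
$$
Thus $\be\mu_j\nu\to\be\eta$ for every $\be\in\Pc(\Gb)$. Since $\be\mu_j\in\Pc(\Gb)$, the closure of $\Pc(\Gb)\nu$ contains $\Pc(\Gb)\eta$. By Lemma~\ref{lem:sat} the system $\nu$ is contractible.

\smallskip

\emph{The Poisson transform is onto.} The negligible sets of $x$ discarded below are determined by countably many systems, and do not depend on the function $f$. Let $f$ be a harmonic function on $\Gb^x$ with $|f|\le1$, let $\al=\al_l$, and let $k\ge l$. By harmonicity $\langle f,(\al U_k)^x\rangle=\langle f,(\al U_k\mu)^x\rangle$. Writing $\mu=S_k+\sum_{j\ge k}t_j\mu_j$ and using \eqref{eq:trunc}, we obtain
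$$
r_k\langle f,\al^x\rangle=\sum_{j\ge k}t_j\langle f,(\al U_k\mu_j)^x\rangle\;,
$$
so that
$$
|\langle f,\al^x\rangle|\le M_k(x)\;,\qquad\text{where}\quad M_k(x)=\sum_{j\ge k}\frac{t_j}{r_k}\,\|(\al U_k\mu_j)^x\|\;.
$$
For $j\ge k$ we have $\al U_k\in\Fc_j$, whence $D(\al U_k,\mu_j)<q_j$. Since $\al U_k\eta=\al\nu_k$,
$$
\int\bigl(M_k(x)-\|(\al\nu)^x\|\bigr)^+d\ka(x)\le\sup_{j\ge k}q_j+\|\al\nu_k-\al\nu\|\xrightarrow[k\to\infty]{}0\;.
$$
Therefore $\inf_kM_k(x)\le\|(\al\nu)^x\|$ almost everywhere. The sequence $(\al_l)$ is fibrewise dense, and we conclude that for a.e.\ $x$ and all $f$ as above
$$
|\langle f,\be\rangle|\le\Bigl\|\int g\nu\,d\be(g)\Bigr\|\qquad\forall\,\be\in L^1(\Gb^x,\la^x)\;.
$$
By the Hahn\,--\,Banach theorem there is $F\in L^\infty(Y^x,\eta^x)$ such that $\langle f,\be\rangle=\int\langle F,g\nu\rangle\,d\be(g)$ for all $\be$, i.e., $f=\Pi^xF$.
\end{proof}

\subsection{One boundary (proof of Theorem~\ref{thm:A})}

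(i)$\implies$(ii) As we have seen in Section~\ref{sec:PB}, the harmonic system is a contractible reference system. Amenability is provided by \cite[Theorem~5.2]{Kai05}: for any equivariant chain with absolutely continuous transition probabilities on a measured groupoid, the groupoid of the action on its Poisson boundary is amenable.

(ii)$\implies$(i) Let $\eta$ be a contractible reference system, and let $q_i=1/(N+i)$ with $N\ge1$. In order to apply Proposition~\ref{prp:block} at each step we have to keep the systems $\nu_i$ contractible. This is automatic for groups, but not for groupoids (see Remark~\ref{rem:EG}), which is the reason for using lazy systems.

Call $\xi\in\Pc(Y)$ \textsf{uniformly absolutely continuous} if $\|(\xi-C\eta)^+\|_\infty\to0$ as $C\to\infty$. Such a system is contractible, because for a.e.\ $g$ and all $A$
$$
g\xi(Y\setminus A)\le C\,g\eta(Y\setminus A)+\|(\xi-C\eta)^+\|_\infty\;.
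$$
Let $\mathcal T$ be the set of $\mu\in\Lc$ for which $\mu\eta$ is uniformly absolutely continuous. It contains $\iota$ and is closed under countable convex combinations. It is closed under convolution as well. Indeed, if $\mu,\mu'\in\mathcal T$ and $\de>0$, then
$$
\mu'\eta\le C'\eta+\rho'\;,\qquad\mu\eta\le C\eta+\rho
$$
for suitable constants and positive systems with $\|\rho'\|_\infty\le\de$ and $\|\rho\|_\infty\le\de/C'$. Hence $\mu\mu'\eta\le CC'\eta+C'\rho+\mu\rho'$, where $\|C'\rho+\mu\rho'\|_\infty\le2\de$.

Suppose that $\mu_1,\dots,\mu_{i-1}\in\mathcal T$ have been chosen. Then $U_i\in\mathcal T$, so that $\nu_i$ is contractible, and Proposition~\ref{prp:block} provides a non-degenerate $(\nu_i,\Fc_i,\ep_i)$-block $\theta_i$. By Egorov's theorem, the convergence $\|((\theta_i\eta)^x-C\eta^x)^+\|\to0$ is uniform on a set $X_i$ whose measure is as close to 1 as we please. Put
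$$
\mu_i^x=\theta_i^x\quad\text{for }x\in X_i\;,\qquad\mu_i^x=\de_x\quad\text{for }x\notin X_i\;.
$$
Then $\mu_i\in\mathcal T$. We take $\ka(X_i)>1-1/i$ so large that $\mu_i$ is still a block.

By Theorem~\ref{thm:tech} we obtain the Poisson boundary $(Y,\nu)$ of $\mu=\sum t_i\mu_i$ with $\|\nu-\eta\|\le3/N$. Almost every $x$ belongs to one of the sets $X_i$, so that
$$
\mu^x=a(x)\de_x+(1-a(x))\theta^x
$$
with $a<1$ and a non-degenerate $\theta$. The systems $\mu$ and $\theta$ have the same harmonic functions and the same stationary systems. Thus $(Y,\nu)$ is the Poisson boundary of~$\theta$. \qed

\subsection{Two boundaries (proof of Theorem~\ref{thm:B})}

We need blocks which work in both directions of time. They will be glued from the factors provided by Lemma~\ref{lem:fact} for $Y$ and $Y'$ by means of the following exhaustion argument.

\begin{lem} \label{lem:coupl}
Let $(\ga_a)$ and $(\ga'_b)$ be finite families of positive systems whose sums belong to $\Pc(\Gb)$, and let $H_{ab}\subset\Gb$ be thick sets. Then there are positive $\om_{ab}\in L^1(\Gb)$ concentrated on $H_{ab}$ such that
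\begin{equation} \label{eq:coupl}
\sum_b\ta\om_{ab}=\so\ga_a\quad\forall\,a\;,\qquad\sum_a\so\om_{ab}=\so\ga'_b\quad\forall\,b\;.
\end{equation}
\end{lem}

\begin{proof}
Consider the families of positive $\om_{ab}\in L^1(\Gb)$ concentrated on $H_{ab}$ which satisfy \eqref{eq:coupl} with $\le$ in place of $=$. By monotone convergence and Zorn's lemma there is a maximal one. Let $d_a$ and $d'_b$ be the differences between the right-hand and the left-hand sides, and let $d=\sum d_a$, $d'=\sum d'_b$. If a set $E\subset X$ is invariant, then the source and the target images of any measure on $\Gb$ agree on $E$, so that $d(E)=d'(E)$. In particular, it is enough to show that $d'=0$.

Suppose that $d'\ne0$, and let $V,W$ be the sets where the densities of $d,d'$ with respect to $\ka$ are positive. The set $E=\{x:\la^x(\Gb^X_W)>0\}$ is invariant by the invariance of the Haar system. The set $\Gb^X_{W\setminus E}$ is negligible in the fibres over $X\setminus E$ and does not meet the fibres over $E$. By quasi-invariance $\ka(W\setminus E)=0$. Hence $d(E)=d'(E)>0$, so that $\ka(V\cap E)>0$, and $\Gb^V_W$ is non-negligible.

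Consequently, there are $a,b$, a constant $c>0$, and a non-negligible set $\Gb^{V_0}_{W_0}$ such that $d_a\ge c\ka$ on $V_0$ and $d'_b\ge c\ka$ on $W_0$. Since $\so\theta_0=\ta\theta_0=\ka$, we can add to $\om_{ab}$ the restriction of $c\theta_0$ to the non-negligible set $H_{ab}\cap\Gb^{V_0}_{W_0}$. This contradicts the maximality.
\end{proof}

\begin{prp} \label{prp:block2}
Let $Y,Y'$ be amenable and jointly SAT. For any $\xi\in\Pc(Y)$, $\xi'\in\Pc(Y')$, $\Fc$, and $\ep$ there is a non-degenerate balanced system $\mu$ such that $\mu$ is a $(\xi,\Fc,\ep)$-block for $(Y,\eta)$, and $\check\mu$ is a $(\xi',\Fc,\ep)$-block for $(Y',\eta')$.
\end{prp}

\begin{proof}
Let $\ga_a,\eta_a$ and $\ga'_b,\eta'_b$ be given by Lemma~\ref{lem:fact} for $Y$ and $Y'$. Disintegrate the inverted measures over the target map:
$$
\check\ga_a=\int\tau_a^x\,d(\so\ga_a)(x)\;,\qquad\check\ga'_b=\int(\tau'_b)^x\,d(\so\ga'_b)(x)\;,\qquad\tau_a,\tau'_b\in\Pc(\Gb)\;.
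$$
Let $\om=(\om_{ab})$ be any family of positive elements of $L^1(\Gb)$ satisfying \eqref{eq:coupl}. Its total mass is 1. Sample a triple $(a,b,h)$ from $\om$, and then independently sample $u$ from $\tau_a^{\ov h}$ and $v$ from $(\tau'_b)^{\un h}$. Denote by $\mu_\om$ the law of $u^{-1}hv$.

The pair $(a,u^{-1})$ is distributed according to $(\ga_a)$. Given this pair, the law of $hv$ is absolutely continuous and depends on $a$ and on the source of $u^{-1}$ only. Hence $\mu_\om=\sum\ga_a\si_a$ for some $\si_a\in\Pc(\Gb)$. In the same way $\check\mu_\om=\sum\ga'_b\si'_b$. Thus $\mu_\om$ is balanced, and $\mu_\om,\check\mu_\om$ satisfy the required bounds on the excess.

The pairs $(\mu_\om\xi,\check\mu_\om\xi')$ form a convex set. We claim that its closure contains the pair $(\sum\ga_a\eta_a,\sum\ga'_b\eta'_b)$. Let $F,F'$ be bounded Borel functions on $Y,Y'$, and let $\de>0$. Put
$$
F_a(y)=\int F(u^{-1}y)\,d\tau_a^{p(y)}(u)\;,
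$$
and define $F'_b$ on $Y'$ in the same way by using $F'$ and $\tau'_b$. By Lemma~\ref{lem:thick} the sets
$$
H_{ab}=\Bigl\{h:\ \langle F_a,h(\tau'_b\xi)\rangle>\wh{F_a}(\ov h)-\de,\quad\langle F'_b,h^{-1}(\tau_a\xi')\rangle>\wh{F'_b}(\un h)-\de\Bigr\}
$$
are thick. For the family $\om$ provided by Lemma~\ref{lem:coupl} we have
\begin{align*}
\langle F,\mu_\om\xi\rangle
&=\sum_{a,b}\int\langle F_a,h(\tau'_b\xi)\rangle\,d\om_{ab}(h)
\ge\sum_a\int\wh{F_a}\,d(\so\ga_a)-\de \\
&\ge\sum_a\int\langle F_a,\eta_a^x\rangle\,d(\so\ga_a)(x)-\de
=\Bigl\langle F,\sum_a\ga_a\eta_a\Bigr\rangle-\de\;,
\end{align*}
and, symmetrically, $\langle F',\check\mu_\om\xi'\rangle\ge\langle F',\sum\ga'_b\eta'_b\rangle-\de$. The claim follows from the Hahn\,--\,Banach theorem.

By Lemma~\ref{lem:fact}(i), for a suitable $\om$ both $\mu_\om$ and $\check\mu_\om$ are blocks. It remains to mix $\mu_\om$ with a small multiple of $\theta_0$.
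\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(ii)$\implies$(i) The systems $\eta,\eta'$ are contractible by Lemma~\ref{lem:thick}. Let $q_i=1/(i+1)$. We inductively choose non-degenerate balanced systems $\mu_i$ such that $(q_i,\mu_i)$ is consistent for $Y$, and $(q_i,\check\mu_i)$ is consistent for $Y'$. At each step this is done by applying Proposition~\ref{prp:block2} to the union of the two sets $\Fc_i$ and to the smaller of the two numbers $\ep_i$. Theorem~\ref{thm:tech} then applies both to $\mu=\sum t_i\mu_i$ and to $\check\mu=\sum t_i\check\mu_i$.

If $(Y,\eta)=(Y',\eta')$, and $\mu_1,\dots,\mu_{i-1}$ are symmetric, then the conditions imposed on $\mu_i$ and on $\check\mu_i$ are the same. The set of blocks being convex, we can replace $\mu_i$ with $\frac12(\mu_i+\check\mu_i)$.

(i)$\implies$(ii) Both spaces are amenable by Theorem~\ref{thm:A}. Take the harmonic systems $\nu,\nu'$ for the reference ones, and let $A,B$ be such that the function \eqref{eq:joint} is not a.e.\ zero. Since $\mu$ is balanced, there is a stationary Markov sequence $(h_n)_{n\in\ZZ}$ in which $\ov{h_n}$ has the law $\ka$, and $h_{n+1}$ is sampled from $\mu^{\un{h_n}}$. The sequence $(h_{-n}^{-1})$ is related to $\check\mu$ in the same way. Let $T$ be the shift, $h_n\circ T=h_{n+1}$. The limits
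$$
\phi=\lim_n h_1\cdots h_n\nu(A)\;,\qquad\phi'=\lim_nh_0^{-1}\cdots h_{1-n}^{-1}\nu'(B)
$$
almost surely exist and belong to $\{0,1\}$.

Given $h_1$, the variables $\phi\circ T$ and $\phi'$ are independent with the means $\nu^{\un{h_1}}(A)$ and $(\nu')^{\ov{h_1}}(B)$. Almost surely, both means are positive if \eqref{eq:joint} is positive at $h_1^{-1}$. Hence $\psi=\phi'\cdot(\phi\circ T)$ has a positive expectation, and by the mean ergodic theorem
$$
\limsup_n\mathbf E\bigl[\phi\cdot(\phi'\circ T^n)\bigr]\ge\limsup_n\mathbf E\bigl[\psi\cdot(\psi\circ T^{n+1})\bigr]\ge(\mathbf E\psi)^2>0\;.
$$
Put $g_n=h_1\cdots h_n$. By stationarity, both $g_n\nu(A)-\phi$ and $g_n^{-1}\nu'(B)-\phi'\circ T^n$ converge to 0 in probability. The laws of $g_n$ are absolutely continuous, so that the essential supremum of \eqref{eq:joint} is 1.
\end{proof}

\section{Group actions} \label{sec:3}

\subsection{Poisson boundaries of groups}

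Let $G$ be a second countable locally compact group. Systems are now just measures, a probability measure on $G$ is non-degenerate if it is equivalent to the Haar measure, and all such measures are balanced. One gets the same boundaries from the absolutely continuous $\mu$ for which only $\sum_{n\ge1}2^{-n}\mu^n$ is non-degenerate, as these two measures have the same bounded harmonic functions.

For $\xi\in\Pc(Y)$ the map $g\mapsto g\xi$ is norm continuous, so that essential suprema over $G$ become ordinary ones. Moreover,
\begin{equation} \label{eq:ac}
g_n\zeta(A)\to1\implies g_n\xi(A)\to1\qquad\text{for probability measures }\xi\prec\zeta\;.
\end{equation}
Hence on a SAT space all measures from $\Pc(Y)$ are contractible. Theorems \ref{thm:A} and~\ref{thm:B} take the following form.

\begin{thm} \label{thm:groups}
Let $G$ act on a space $Y$ with a quasi-invariant probability measure~$\eta$.
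\begin{enumerate}[{\rm (i)}]
\item The space $Y$ is the Poisson boundary of a non-degenerate random walk if and only if it is amenable and $\sup_g g\eta(A)=1$ whenever $\eta(A)>0$. The harmonic measures of such walks are then dense in $\Pc(Y)$.
\item The space $Y$ is the Poisson boundary of a non-degenerate symmetric random walk if and only if it is amenable and $\sup_g\min\{g\eta(A),g^{-1}\eta(B)\}=1$ whenever $\eta(A),\eta(B)>0$.
\end{enumerate}
\end{thm}

\begin{cor}
Let $Y$ be an equivariant quotient of the Poisson boundary of a non-degenerate random walk on $G$. If $Y$ is amenable, then it is the Poisson boundary of a non-degenerate measure $\mu$. If $G$ is amenable, then this is always the case, and $\mu$ can be chosen in such a way that $\check\mu$ is Liouville.
\end{cor}

\begin{proof}
The SAT property passes to quotients. If $G$ is amenable, then all its actions are amenable, and $Y$ is jointly SAT with the one-point space.
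\end{proof}

Non-Liouville measures with a Liouville reflection were constructed by Alpeev \cite{Alp21} on all countable amenable groups which admit a non-degenerate non-Liouville measure. Here the non-trivial boundary is prescribed in advance.

\begin{rem} \label{rem:EG}
Let $Y$ be any amenable $G$-space. Then $Y\times\NN$ is an amenable space of the product of $G$ and the full equivalence relation on $\NN$. A dense sequence $(\eta^n)$ of reference measures in $\Pc(Y)$ is a contractible reference system on $Y\times\NN$. By Theorem~\ref{thm:A}, the space $Y$ is the Poisson boundary of a non-degenerate $G$-equivariant chain on $G\times\NN$, cf.\ \cite{EG93,AEG94}. A constant sequence $(\eta^n)$ is contractible only if $Y$ is SAT, so that for groupoids contractibility does depend on the reference system.
\end{rem}

\subsection{Lattices}

\begin{thm} \label{thm:lattice}
Let $\Gamma$ be a lattice in $G$, let $\mu$ be a non-degenerate probability measure on $G$, and let $Y,Y'$ be the Poisson boundaries of $\mu,\check\mu$. Then $Y,Y'$, considered as $\Gamma$-spaces, are the Poisson boundaries of a fully supported probability measure on $\Gamma$ and of its reflection. If $\mu$ is symmetric, then this measure can be chosen symmetric.
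\end{thm}

\begin{proof}
We verify condition (ii) of Theorem~\ref{thm:B} for $\Gamma$. Let $\nu,\nu'$ be the harmonic measures.

It is well known that amenability passes to $\Gamma$. Indeed, along a subsequence $\int\|g\vt_n^y-\vt_n^{gy}\|\,d\nu(y)\to0$ for a.e.\ $g\in G$. The set of such $g$ is closed under multiplication, and therefore coincides with $G$. It remains to take the images of $\vt_n^y$ under a $\Gamma$-equivariant Borel map $G\to\Gamma$.

Now consider the groupoid of the action of $G$ on $X=G/\Gamma$ with the invariant probability measure. The constant system $\mu$ on this groupoid is balanced. Its forward and backward boundaries are $Y\times X$ and $Y'\times X$, with the constant harmonic systems $\nu$ and $\nu'$. By Theorem~\ref{thm:B} they are jointly SAT. Let $K$ be a compact neighbourhood of the identity which projects to $X$ injectively. Given non-negligible $A\subset Y$ and $B\subset Y'$, consider the function \eqref{eq:joint} for the sets
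$$
\{(ky,k\Gamma):k\in K,\ y\in A\}\;,\qquad\{(ky,k\Gamma):k\in K,\ y\in B\}\;.
$$
It vanishes except on the morphisms from $l\Gamma$ to $k\Gamma$ with $k,l\in K$. Such a morphism is labelled by $k\ga l^{-1}$ with $\ga\in\Gamma$, and the value of the function on it is
$$
\min\bigl\{\ga l^{-1}\nu(A),\ \ga^{-1}k^{-1}\nu'(B)\bigr\}>0\;.
$$
These morphisms form a non-negligible set, so that the above expression tends to~1 along a sequence $(k_n,\ga_n,l_n)$. We may assume that $k_n\to k$ and $l_n\to l$. Then $\ga_nl^{-1}\nu(A)\to1$ and $\ga_n^{-1}k^{-1}\nu'(B)\to1$ by norm continuity. By \eqref{eq:ac} we obtain $\ga_n\nu(A)\to1$ and $\ga_n^{-1}\nu'(B)\to1$.
\end{proof}

\subsection{The harmonic measure cannot be prescribed}

A harmonic measure is necessarily stationary. We show that adding this condition to amenability and SAT does not characterize harmonic measures.

\begin{thm} \label{thm:exact}
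Let $G$ be the group of the maps $z\mapsto6^kz+b$ with $k\in\ZZ$, $b\in\ZZ[1/6]$. Its action on the field of $2$-adic numbers $\QQ_2$ with the Haar class is amenable and SAT. There is a probability measure $\ov\nu$ in this class which is stationary for a fully supported measure on $G$, and such that $(\QQ_2,\ov\nu)$ is not the Poisson boundary of any probability measure on~$G$.
\end{thm}

\begin{proof}
The group $G$ is solvable, so that all its actions are amenable. Let $Y=\QQ_2\times\QQ_3$ with a reference measure $\eta$ from the Haar class, and let $O=\ZZ_2\times\ZZ_3$ be the product of the rings of integers. For a non-negligible $A\subset Y$ there are cosets $b_n+6^nO$ in which the density of $A$ tends to 1. We can take $b_n\in\ZZ[1/6]$, because this subgroup is dense in $Y$. The maps $g_nz=6^{n+m}z+b_n$ satisfy $\liminf_ng_n\eta(A)\ge\eta(6^{-m}O)$. As $m$ is arbitrary, $Y$ is SAT, and so is its quotient~$\QQ_2$.

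We shall realize $Y$ as the boundary of a measure $\mu$ whose Green function can be recovered from the projection $\ov\nu$ of the harmonic measure to $\QQ_2$. Let finite sets $F_n$ increase to $G$. We build a consistent sequence of non-degenerate blocks in stages. Stage $n$ consists of $N_n\ge2$ steps with $q_i=1/N_n$. At all steps but the last one $\mu_i$ is taken from Proposition~\ref{prp:block}.

Let $i$ be the last step of stage $n$, let $\theta$ be a non-degenerate $(\nu_i,\Fc_i,\ep_i)$-block, and put $r=r_{i+1}$. Choose $0<c_n<\min\{t_i,r^2/n\}$ so small that
$$
\mu_i=(1-c_n/t_i)\,\theta+(c_n/t_i)\,\de_v
$$
is a block for every $v\in G$. The measures
$$
R_n=\sum_{k\ge0}\bigl(S_i+(t_i-c_n)\theta\bigr)^k\;,\qquad\xi=rR_n\eta
$$
do not depend on $v$, and $\|R_n\|\le1/r$. Iterating \eqref{eq:trunc} gives
\begin{equation} \label{eq:atom}
\nu_{i+1}=\xi+c_nR_n\de_v\nu_{i+1}\;,
\end{equation}
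so that $\|\nu_{i+1}-\xi\|\le r/n$. Take a finite set $L\supset F_n$ with $R_n(G\setminus L)<1/n$. A non-trivial element of $G$ has at most one fixed point in $\QQ_2$. Hence there is a small ball in $\QQ_2$ whose preimage $A_n\subset Y$ satisfies
$$
\xi(wA_n)<c_n/n\;,\qquad u^{-1}wA_n\cap A_n=\varnothing\qquad\forall\,w\in F_n,\ u\in L\setminus\{w\}\;.
$$
By the SAT property we can choose $v$ with $v\xi(Y\setminus A_n)<r/n$, and then $v\nu_{i+1}(A_n)>1-2r/n$. For $w\in F_n$ the sum $\sum_uR_n(u)\,v\nu_{i+1}(u^{-1}wA_n)$ differs from $R_n(w)$ by at most $\|R_n\|\cdot2r/n+1/n\le3/n$. By \eqref{eq:atom},
\begin{equation} \label{eq:green}
\bigl|\nu_{i+1}(wA_n)/c_n-R_n(w)\bigr|\le4/n\qquad\forall\,w\in F_n\;.
\end{equation}
We finish the stage by choosing $N_{n+1}$ with $3/N_{n+1}\le2^{-n}\min_{k\le n}c_k/k$.

Stage $n$ contributes 1 to $\sum q_i$ and $1/N_n$ to $\sum q_i^2$. Theorem~\ref{thm:tech} gives a fully supported measure $\mu$ with the Poisson boundary $(Y,\nu)$. Its random walk is not Liouville, hence transient, so that the Green function $R=\sum_{k\ge0}\mu^k$ is finite. For the last step $i$ of stage $n$ we have $\|\nu-\nu_{i+1}\|\le c_n/n$ by \eqref{eq:rate}, and $\sum_kS_i^k\le R_n\le R$. Therefore $R_n\to R$ pointwise, and by \eqref{eq:green}
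$$
\nu(wA_n)/c_n\to R(w)\qquad\forall\,w\in G\;.
$$

Let $\mu'$ be any probability measure on $G$ with $\mu'\ov\nu=\ov\nu$. Since the sets $A_n$ come from $\QQ_2$, we have $\sum_g\mu'(g)\nu(g^{-1}wA_n)=\nu(wA_n)$. By Fatou's lemma
$$
\sum_g\mu'(g)R(g^{-1}w)\le R(w)\qquad\forall\,w\in G\;.
$$
Thus the Green kernels $g\mapsto R(g^{-1}w)$, and with them all potentials of $\mu$, are $\mu'$-superharmonic. Every non-negative harmonic function of a transient chain is an increasing limit of potentials \cite[Chapter~6]{Woe09}. If $0\le f\le1$ is $\mu$-harmonic, it follows that $f$ and $1-f$ are both $\mu'$-superharmonic, i.e., $f$ is $\mu'$-harmonic.

In particular, this applies to the Poisson transform of the indicator function of $\QQ_2\times\ZZ_3$. By the injectivity of the Poisson transform on $L^\infty(Y)$, it is not the transform of any function on $\QQ_2$. Hence $(\QQ_2,\ov\nu)$ is not the Poisson boundary of~$\mu'$.
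\end{proof}

\subsection{Degenerate random walks}

The harmonic measure of a degenerate walk is still contractible, but it need not be quasi-invariant. The corresponding weaker version of the SAT property is not sufficient for realization.

\begin{prp} \label{prp:deg}
There are a countable amenable group $G$ and a $G$-space $Y$ such that $\Pc(Y)$ contains a contractible measure, but $Y$ is not the Poisson boundary of any probability measure on $G$.
\end{prp}

\begin{proof}
The group $G_0$ of finitary permutations of $\NN$ has the infinite conjugacy class property. Therefore it carries a fully supported measure with a non-trivial Poisson boundary $(Y_0,\eta_0)$ \cite{FHTV19}. Being non-trivial and SAT, this space has no atoms. Let $C$ be a countable $G_0$-invariant algebra generating the Borel sets of $Y_0$, considered as a group under the symmetric difference. Then $G=C\rtimes G_0$ is an amenable torsion group. It acts on $Y=Y_0\times\{0,1\}$, where $E\in C$ exchanges the two sheets over $E$. The exchange $z$ over the whole of $Y_0$ is central. By using $G_0$ and $z$ one sees that $\eta_0\otimes\de_0$ is contractible.

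Suppose that $(Y,\nu)$ is the Poisson boundary of a measure $\mu$. Since $G$ is torsion, the semigroup $H$ generated by the support of $\mu$ is a subgroup. By stationarity $g\nu\sim\nu$ for $g\in H$. The function $\mathbf 1_H$ is harmonic, and therefore it is the Poisson transform of a function with values in $[0,1]$. Hence $g\nu\perp\nu$ for $g\notin H$.

Take $E\in C$ with $0<\nu(E\times\{0,1\})<1$. The exchanges over $E$ and over its complement each fix a set of positive measure $\nu$ pointwise, so that they belong to $H$. Their product is $z$, whence $z\nu\sim\nu$. Now let $g_n\nu(Y_0\times\{0\})\to1$. By \eqref{eq:ac} we also have $g_n\nu(Y_0\times\{1\})=g_nz\nu(Y_0\times\{0\})\to1$, which is impossible.
\end{proof}

\end{document}
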